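\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\GG{\mathcal{G}}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\begin{center}
\textbf{A $C^{1+\alpha}$ closing lemma for conservative diffeomorphisms\\ via random perturbations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip .5cm
\centerline{Abstract}
\vskip .5cm

We establish the closing lemma in a H\"older topology $C^{1+\alpha}$ for volume-preserving and symplectic diffeomorphisms of closed manifolds of arbitrary dimension. The exponent $\alpha>0$ depends only on the dimension, and a perturbation of size $\eps$ produces a closed orbit whose period is polynomial in $1/\eps$. Furthermore, we deduce that periodic points are generically dense in this topology.

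\vskip .5cm
\leftline{Keywords: closing lemma, conservative dynamics, random perturbations}
\leftline{MSC2020 number: 37C20, 37C25, 37J11, 60J05}

\section{Introduction}

In this paper, we create periodic orbits by perturbing a diffeomorphism that preserves a volume form or a symplectic form. We prove that every point can be made periodic by a conservative perturbation that is small in a \textit{H\"older topology} $C^{1+\alpha}$, with $\alpha>0$. Furthermore, we bound the period of the new orbit. Finally, we obtain the \textit{general density theorem} in the same topology.

The \textit{$C^r$ closing problem} asks whether a non-wandering point becomes periodic after a $C^r$-small perturbation. For $r>1$, it is the tenth problem on Smale's list \cite{smale}. Its conservative version goes back to Poincar\'e's question on the density of periodic motions in mechanics. In this version, all points are non-wandering, and the perturbation must preserve the given structure. We refer to \cite{AZ,irie} for surveys.

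Pugh \cite{pugh} solved the problem for $r=1$. Next, Pugh and Robinson \cite{PR} treated volume-preserving, symplectic, and Hamiltonian systems in the $C^1$ topology, and Ma\~n\'e \cite{mane} proved the $C^1$ ergodic closing lemma. In the opposite direction, Herman \cite{herman} showed that the closing lemma for Hamiltonian flows fails when $r$ is large.

In dimension two, the conservative problem is solved for $r=\infty$. This is due to Asaoka and Irie \cite{AI} for Hamiltonian maps, and to Cristofaro-Gardiner, Prasad, and Zhang \cite{CPZ} and Edtmair and Hutchings \cite{EH} for area-preserving maps. In higher dimensions, the cases $r>1$ have remained open; see, for instance, the introduction of \cite{CST}.

The known methods have the following limitations. Firstly, Pugh's argument moves points inside small boxes by a fixed fraction of the size of the box. The $C^1$ norm of such a perturbation does not depend on the scale, but its $C^{1+\alpha}$ norm blows up as the box shrinks.

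Secondly, the results in \cite{AI,CPZ,EH} rest on Floer-theoretic invariants that are specific to low dimensions. The same is true of the period bounds in \cite{EH}.

Finally, the results for $r>1$ in higher dimensions require special dynamics. Examples are partial hyperbolicity with a one-dimensional center \cite{GS}, rigidity properties of pseudo-rotations \cite{CS}, and invariant Lagrangian submanifolds \cite{CST}.

Our results hold in every dimension $d\geq 2$ and without hypotheses on the dynamics. They are the following:
\begin{itemize}
\item[i.] Every point of a conservative $C^2$ diffeomorphism can be closed by a $C^{1+\alpha}$-small perturbation, where $\alpha$ depends only on $d$. In the symplectic case, the perturbation is Hamiltonian.
\item[ii.] The period is at most a power of the inverse of the size of the perturbation.
\item[iii.] A $C^{1+\alpha}$-generic conservative diffeomorphism has dense periodic points.
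\end{itemize}
Next, we give the precise statements and explain the strategy.

\subsection{Main results and the plan of the paper}

Let $M$ be a closed connected smooth manifold of dimension $d\geq2$, and let $\omega$ be a smooth volume form or a smooth symplectic form on $M$. We rescale $\omega$ so that the associated volume, $m$, is a probability measure. A smooth vector field $\xi$ is \textit{exact} if the form $\iota_\xi\omega$ is exact. We denote by $\GG$ the group generated by the time-one maps of exact vector fields. Its elements are smooth and preserve $\omega$. In the symplectic case, they are Hamiltonian. We embed $M$ in a Euclidean space, which provides a Riemannian metric and $C^r$ norms for maps. Set
\[
\alpha=\frac{1}{5000\,d^2},\qquad A=11000\,d^3 .
\]
Our main result is:

\begin{theorem}\label{main}
Let $f$ be a $C^2$ diffeomorphism of $M$ that preserves $m$. There exists $\eps_0>0$ with the following property. For every $x\in M$ and $0<\eps<\eps_0$, there is $\psi\in\GG$ with
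\[
\|\psi-\id\|_{C^{1+\alpha}}\leq\eps
\]
such that $f\circ\psi$ has a periodic point of period at most $\eps^{-A}$ within distance $\eps$ of $x$.
\end{theorem}

This theorem has two consequences.

\begin{corollary}[Closing lemma]\label{closing}
Let $f$ be a $C^2$ diffeomorphism that preserves $\omega$, and let $x\in M$. Then $f$ is a $C^{1+\alpha}$ limit of $\omega$-preserving diffeomorphisms for which $x$ is periodic. These are as smooth as $f$, and they are Hamiltonian if $f$ is.
\end{corollary}

\begin{corollary}[General density theorem]\label{density}
Let $\mathcal D$ be the closure in $\mathrm{Diff}^{1+\alpha}(M)$ of the set of $\omega$-preserving $C^2$ diffeomorphisms. For every map in a dense $G_\delta$ subset of $\mathcal D$, the periodic points are dense in $M$.
\end{corollary}

\begin{remark}
The exponents are not optimized. Our argument does not reach the $C^2$ topology, and it does not apply to dissipative maps.
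\end{remark}

An orbit is easy to close if its \textit{first} return to a small cube lands very near its starting point. We show that a random perturbation produces such a return with positive probability.

Section \ref{sec:prelim} fixes the scales and describes the elementary perturbations. In Section \ref{sec:slow}, we assume that fast returns to small cubes are rare. After conditioning on a long piece of the random orbit, its continuation behaves like a Markov chain that preserves the volume. An entropy estimate prevents this chain from avoiding all the positions that allow closing. This part uses no regularity of the map.

In Section \ref{sec:fast}, we deal with fast returns by a second, coarser random perturbation. Where the derivative of the iterates of $f$ becomes large, this perturbation makes a fast return improbable. Where it stays moderate, a fast return can be closed directly, outside a set of small volume. The proofs of the main results conclude that section.

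Two ingredients come from other contexts. Bounding a Dirichlet form by the decay of entropy is a standard tool in probability \cite{GPV,BDKY}. Kaloshin and Hunt \cite{KH} estimated the probability of near-periodic behavior under random perturbations in order to count periodic points. Local conservative perturbations at a prescribed scale also appear in the recent work \cite{generg} on the $C^1$ topology.

\section{Preliminaries and standing assumptions}\label{sec:prelim}

Throughout, $f$ is as in Theorem \ref{main}. The letters $C$ and $c$ stand for positive constants that depend only on $M$, $\omega$, and $f$.

\subsection{Charts and vector fields}

We fix a finite atlas in whose charts $\omega$ is the standard constant form and $m$ is the Lebesgue measure. We take the images to be Euclidean balls and assume that each chart extends to a larger ball. Hence, the coordinate and Riemannian distances are comparable. There is $c_0>0$ such that every ball $B(y,c_0)$ lies in the domain of a chart. The first such chart in the list is the \textit{chart of $y$}. Cubes are always coordinate cubes in one of these charts.

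We also fix exact vector fields $\xi_1,\dots,\xi_\nu$ that span every tangent space. They are obtained by cutting off constant fields, as in the proof of Lemma \ref{cutoff} below. For $w\in\RR^\nu$, we denote by $\Theta_w$ the time-one map of $\sum_a w_a\xi_a$.

\subsection{The scales}

All scales are powers of an integer $K$, which is assumed to be sufficiently large in terms of $M$, $\omega$, and $f$. Set
\begin{equation}\label{scales}
\begin{gathered}
n=K^{4d+7},\qquad \Lambda=n^{9d+5},\qquad \Gamma=\Lambda^3,\\
R=\Gamma^{-5},\qquad \gamma=\Gamma^{-7},\qquad \theta=n^{-9}\gamma,\\
\delta=\Gamma^{-9},\qquad \rho=\delta K^{-2},\qquad \tau=\delta K^{-3},\qquad L=\delta^{-d-1}.
\end{gathered}
\end{equation}
Note that $\Gamma\geq n^{69}$ and
\begin{equation}\label{Nbound}
\delta=K^{-N},\qquad N=27(9d+5)(4d+7)\leq 2329\,d^2 .
\end{equation}
In particular, $\log L$ and $\log(1/\tau)$ are at most $C\log K$.

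Given $x\in M$, let $U$ be the half-open cube of side $1/K$ centered at $x$, in the chart of $x$. Thus, $m(U)=K^{-d}$. We partition $U$ into a family $\mathcal Q$ of half-open cubes of side $\delta$.

\subsection{Elementary perturbations}

\begin{definition}
A map $\varphi\in\GG$ is \emph{small} if
\[
\|\varphi-\id\|_{C^1}\leq \frac CK,\qquad \|\varphi-\id\|_{C^2}\leq \frac{C}{K\rho}.
\]
\end{definition}

A product of small maps with disjoint supports is small, with the same constant. A composition of three small maps is small, with a larger constant. By interpolation and \eqref{Nbound}, a small map satisfies
\begin{equation}\label{holder}
\|\varphi-\id\|_{C^{1+\alpha}}\leq CK^{-1}\rho^{-\alpha}=CK^{-1+(N+2)\alpha}\leq CK^{-1/2}.
\end{equation}

For a cube $P$ of side $s$, let $P^\kappa$ be the closed concentric cube of side $(1-2\kappa)s$.

\begin{lemma}\label{cutoff}
Let $P$ be a cube of side $s\leq1$, and let $0<\kappa\leq1/4$ satisfy $\kappa s\geq\rho$. Let $\xi$ be a smooth $\omega$-preserving vector field on $P$ with $\|\xi\|_{C^3}\leq C\kappa^2s/K$. Then there is a small map, supported in the interior of $P$, that agrees on $P^\kappa$ with the time-one map of $\xi$. It depends continuously on $\xi$.
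\end{lemma}

\begin{proof}
The form $\iota_\xi\omega$ is closed. Let $\beta$ be the primitive given by Poincar\'e's formula, based at the center of $P$. Then $|\beta|\leq Cs\|\xi\|_{C^3}$ and $|D^j\beta|\leq C\|\xi\|_{C^3}$ for $1\leq j\leq3$. Choose a function $\chi$, supported in the interior of $P$ and equal to $1$ on $P^{\kappa/2}$, with $|D^j\chi|\leq C(\kappa s)^{-j}$ for $j\leq3$. The equation $\iota_{\tilde\xi}\omega=d(\chi\beta)$ defines an exact field with
\[
|D^j\tilde\xi|\leq CK^{-1}(\kappa s)^{1-j},\qquad j=0,1,2 .
\]
By Gronwall's inequality, its time-one map is small. Trajectories that start in $P^\kappa$ stay for a unit time in $P^{\kappa/2}$, where $\tilde\xi=\xi$.
\end{proof}

\section{Closing in the absence of fast returns}\label{sec:slow}

Here, we introduce a random map $h$ supported in $U$, and we show that it creates a closable orbit whenever fast returns are rare.

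\subsection{The fine random perturbation}

For $Q\in\mathcal Q$, let $Q'$ be the half-open cube obtained by removing from $Q$ a margin of width $\delta/K$. A \textit{site} is a point of the grid of mesh $\rho$, through the corners of $U$, that lies in the closure of some $Q'$. For each site $z$ and each $v\in[-2\tau,2\tau]^d$, Lemma \ref{cutoff} gives a small map $\varphi_{z,v}$. It is supported in $\{|y-z|_\infty<2\rho\}$ and equals $y\mapsto y+v$ on $\{|y-z|_\infty\leq\rho\}$.

We give the sites independent \textit{labels} $(\sigma_z,v_z)$, uniformly distributed in $\{0,1\}\times[-2\tau,2\tau]^d$. A site $z$ is \textit{active} if $\sigma_z=1$ and $\sigma_{z'}=0$ for all other sites with $|z'-z|_\infty\leq4\rho$. Define
\[
h=\prod_{z\ \mathrm{active}}\varphi_{z,v_z}.
\]
The supports are disjoint, so $h$ is small. Moreover, $h(Q)=Q$ for all $Q\in\mathcal Q$.

For $y\in U$, let $I(y)$ be the set of sites with $|z-y|_\infty\leq6\rho$. For $y\notin U$, let $I(y)=\emptyset$. We use two properties of $h$.
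\begin{itemize}
\item[i)] The point $h(y)$ depends only on the labels in $I(y)$. The sites of $I(y)$ lie in the same cube $Q$ as $y$.
\item[ii)] For $y\in Q'$, choose measurably a site $z(y)$ with $|z(y)-y|_\infty\leq\rho$. We say that $h$ is \textit{clean at $y$} if $z(y)$ is the only site of $I(y)$ with $\sigma_z=1$. This event has probability at least $c$. Conditionally on it, $h(y)$ is uniform in $y+[-2\tau,2\tau]^d$.
\end{itemize}

Let $F:M\to M$ be a Borel bijection that preserves $m$. Let $X_0$ have law $m$ and be independent of $h$. Set
\[
g=F\circ h,\qquad X_t=g^t(X_0).
\]
Since $g$ preserves $m$, the sequence $(X_t)$ is stationary. The goal of this section is the following.

\begin{proposition}\label{slow}
Suppose that
\begin{equation}\label{nofast}
\PP\big(X_0\text{ and }X_t\text{ lie in the same }Q\in\mathcal Q\text{ for some }1\leq t\leq n\big)\leq n^{-2}.
\end{equation}
Then there are a realization of $h$ and a small map $\varphi$ such that $F\circ h\circ\varphi$ has a periodic point in $U$ of period at most $L$.
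\end{proposition}

\subsection{Cubes visited once}

Let $S_t$ be the event that, for some $Q\in\mathcal Q$, we have $X_t\in Q'$, there is exactly one $s\in[0,t)$ with $X_s\in Q$, and $X_s\in Q'$ for this $s$.

\begin{lemma}\label{once}
Under \eqref{nofast}, there is an integer $T$ with $1\leq T\leq L-n$ such that
\[
\sum_{t=T}^{T+n-1}\PP(S_t)\geq \frac{c\,nK^{-d}}{\log K}=\frac{cK^{3d+7}}{\log K}.
\]
\end{lemma}

\begin{proof}
Fix $h$ and $Q$. Let $\Phi:Q\to Q$ be the first return map of $g^{-1}$, let $T_1$ be the return time, and set $T_2=T_1+T_1\circ\Phi$. The map $\Phi$ is defined almost everywhere and preserves $m$. By Kac's lemma \cite{kac}, $\int_QT_1\,dm\leq1$. Set $Q''=Q'\cap\Phi^{-1}(Q')$. By stationarity,
\begin{equation}\label{St}
\PP(S_t)=\EE\sum_Q m\big(Q''\cap\{T_1\leq t<T_2\}\big).
\end{equation}
Since $T_2\geq2\sqrt{T_1\cdot (T_1\circ\Phi)}$, we have $\int_Q\log(T_2/T_1)\,dm\geq\delta^d\log2$. The set $Q\setminus Q''$ has measure $a\leq4d\,\delta^d/K$. Thus, Jensen's inequality gives
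\[
\int_{Q\setminus Q''}\log T_2\,dm\leq a\log\frac2a\leq C\delta^d\,\frac{\log K}{K}.
\]
Because $\sum_{T_1\leq t<T_2}1/t\geq\log(T_2/T_1)$, it follows that
\[
\sum_{t\geq1}\frac{\PP(S_t)}{t}\geq\frac{K^{-d}}2 .
\]

Forward and backward return times have the same distribution. Hence, by \eqref{nofast} and \eqref{St}, the terms with $t<n$ contribute at most $1/n$. Moreover, \eqref{St} yields $\sum_t\PP(S_t)\leq\#\mathcal Q=K^{-d}\delta^{-d}$, so the terms with $t\geq L$ contribute at most $K^{-d}\delta$. Therefore, the terms with $n\leq t<L$ add up to at least $K^{-d}/4$.

Split this range into the blocks $[jn,(j+1)n)$, $1\leq j<L/n$. If $\Sigma$ is the largest sum of $\PP(S_t)$ over a block, then
\[
\frac{K^{-d}}4\leq\sum_{j<L/n}\frac{\Sigma}{jn}\leq \frac{C\,\Sigma\log K}{n}.\qedhere
\]
\end{proof}

We fix this $T$ and set $J=I(X_0)\cup\dots\cup I(X_{T-1})$. Let $\mathcal F$ be the $\sigma$-algebra generated by $X_0$, $J$, and the labels in $J$. The points $X_0,\dots,X_T$ are $\mathcal F$-measurable. Given $X_0$, each event $\{J=J_0\}$ depends only on the labels in $J_0$. Hence, conditionally on $\mathcal F$, the labels outside $J$ are independent and keep their original law.

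A cube $Q$ is \textit{good} if there is exactly one $s\in[0,T)$ with $X_s\in Q$, and the point $a_Q=X_s$ lies in $Q'$. For a good cube, define the \textit{target}
\[
W_Q=\{y\in Q':\ |y-a_Q|_\infty\leq13\rho\}.
\]
Let $V$ and $W$ be the unions, over the good cubes, of the sets $Q'$ and $W_Q$, respectively. Both are determined by $\mathcal F$. A point $y\in Q'$, with $Q$ good, is \textit{fresh} if $|y-a_Q|_\infty>12\rho$. By i), a fresh point satisfies $I(y)\cap J=\emptyset$. Thus, ii) holds at fresh points conditionally on $\mathcal F$.

\subsection{An entropy estimate}

Conditionally on $\mathcal F$, let $h_T,h_{T+1},\dots$ be independent copies of $h$. That is, we keep the labels in $J$ and resample the others at each step. Define the Markov chain
\[
Y_T=X_T,\qquad Y_{t+1}=F(h_t(Y_t)).
\]

\begin{lemma}\label{hit}
With both sums taken over $T\leq t<T+n$,
\[
\sum_t\PP(Y_t\in V)\leq CK^{3d}\sum_t\PP(Y_t\in W)+CK^{3d+6}\log K .
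\]
\end{lemma}

\begin{proof}
We work conditionally on $\mathcal F$. Let $t_1$ be the first time at which $Y_t\in V\setminus W$ and $h_t$ is clean at $Y_t$. By ii), the expected number of times $t\leq t_1$ with $Y_t\in V\setminus W$ is at most $C$. Given $t_1<\infty$ and $Y_{t_1}$, the point $Y_{t_1+1}$ has a density bounded by $\tau^{-d}$. By the strong Markov property, it suffices to prove the estimate, on an arbitrary finite time interval, for a chain whose initial density is bounded by $\tau^{-d}$.

Let $u$ be the density at some time. After the random map, the density is $u'=\EE[u\circ h^{-1}]$, and at the next time it is $u'\circ F^{-1}$. Let $H(u)=\int u\log u\,dm$. We use the inequality $a\log(a/b)-a+b\geq(\sqrt a-\sqrt b)^2$ and the fact that $h$ preserves $m$. They give
\begin{equation}\label{entropy}
\begin{split}
H(u)-H(u')&=\EE\int\Big(u\log\frac{u}{u'\circ h}-u+u'\circ h\Big)dm\geq\sum_Q\mathcal E_Q,\\
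\mathcal E_Q&:=\EE\int_Q\big(\sqrt u-\sqrt{u'\circ h}\big)^2dm .
\end{split}
\end{equation}

Fix a good cube $Q$, and divide $Q'$ into at most $K^{3d}$ \textit{cells} of side $\tau$. Write $u(b)=\int_bu\,dm$. Suppose that the cell $b$ consists of fresh points and that $b'$ is equal or adjacent to $b$. By ii) and the triangle inequality in $L^2(b\times b')$,
\[
\mathcal E_Q\geq c\tau^{-d}\int_b\int_{b'}\big(\sqrt{u(y)}-\sqrt{u'(z)}\big)^2dz\,dy\geq c\big(\sqrt{u(b)}-\sqrt{u'(b')}\big)^2 .
\]
If $b'$ is also fresh, we apply this to $(b,b')$ and $(b',b')$ and get
\begin{equation}\label{adjacent}
\big|\sqrt{u(b)}-\sqrt{u(b')}\big|\leq C\sqrt{\mathcal E_Q}.
\end{equation}

Let $b$ be a cell that is not contained in $W_Q$. Join it to the cell of $a_Q$ by a path of at most $dK^3$ adjacent cells, and stop at the first cell contained in $W_Q$. All cells of the stopped path are fresh, because $13\rho-2\tau>12\rho$. Hence, \eqref{adjacent} gives
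\[
u(b)\leq2u(W_Q)+CK^6\mathcal E_Q .
\]
This bound is trivial for cells contained in $W_Q$. Summing over the cells and the good cubes, and using \eqref{entropy}, we obtain
\[
u(V)\leq2K^{3d}u(W)+CK^{3d+6}\big(H(u)-H(u')\big).
\]
Since $H(u'\circ F^{-1})=H(u')$, the last term telescopes in time. To conclude, observe that $H\geq0$ and that the initial value of $H$ is at most $d\log(1/\tau)\leq C\log K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Let $B_X$ be the event that $X_T,\dots,X_{T+n-1}$ visit some cube of $\mathcal Q$ at two different times, and define $B_Y$ in the same way. By \eqref{nofast} and stationarity, $\PP(B_X)\leq1/n$.

By i), before the first such repetition, no label outside $J$ is consulted twice. Therefore, conditionally on $\mathcal F$, the sequences $X$ and $Y$ have the same law up to and including the time of that repetition. In particular, $\PP(B_Y)=\PP(B_X)$, and the conditional laws agree outside these events.

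Outside $B_X$, the event $S_t$ implies $X_t\in V$, for $T\leq t<T+n$. Thus, Lemma \ref{once} gives
\[
\sum_t\PP(Y_t\in V)\geq \frac{cK^{3d+7}}{\log K}-1 .
\]
By Lemma \ref{hit}, $\sum_t\PP(Y_t\in W)\geq cK^7/\log K>n\,\PP(B_Y)$. Consequently, there are a time $t\in[T,T+n)$ and a realization such that $B_X$ does not occur and $X_t\in W_Q$ for a good cube $Q$.

Write $a_Q=X_s$ with $s<T$. Then $X_j\notin Q$ for $s<j<t$, and $|X_t-X_s|_\infty\leq13\delta K^{-2}$. The cube of side $\delta/K$ centered at $X_s$ lies in $Q$. We apply Lemma \ref{cutoff} in this cube, with $\kappa=1/4$ and the constant field $X_s-X_t$. It gives a small map $\varphi$, supported in $Q$, with $\varphi(X_t)=X_s$. The map $g\circ\varphi$ sends $X_t$ to $X_{s+1}$, and $X_j$ to $X_{j+1}$ for $s<j<t$. Hence, $X_t\in U$ is periodic, with period $t-s\leq L$.
\end{proof}

\section{Fast returns and the closing lemma}\label{sec:fast}

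We now show that either an orbit can be closed directly or \eqref{nofast} holds after a preliminary perturbation. Then, we prove Theorem \ref{main} and its corollaries.

\subsection{Tame orbits}

A sequence $(z_j)$ is an \textit{$\eta$-pseudo-orbit} of a map $F$ if $\dist(z_{j+1},F(z_j))\leq\eta$ for all $j$.

\begin{lemma}\label{linear}
Let $F$ be $f$ or $f^{-1}$, let $q\leq n$, and set $y_j=F^j(y)$ and $A_{ij}=DF^{j-i}(y_i)$. Suppose that $\|A_{ij}\|\leq\Gamma$ for $0\leq i\leq j\leq q$.
\begin{itemize}
\item[i)] Let $0<\eta\leq\Gamma^{-3}$, and let $z_0,\dots,z_q$ be an $\eta$-pseudo-orbit of $F$ with $\dist(z_0,y)\leq\sqrt\eta/(2\Gamma)$. Then the vectors $e_j=\exp_{y_j}^{-1}(z_j)$ satisfy
\[
|e_j|\leq\sqrt\eta,\qquad |e_j-A_{0j}e_0|\leq Cn\Gamma\eta .
\]
\item[ii)] If $\dist(y_q,y)\leq R$, then, in the chart of $y$, we have $\|D^2F^q\|\leq\Gamma^4$ on the coordinate ball of radius $\Gamma^{-4}$ around $y$.
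\end{itemize}
\end{lemma}

\begin{proof}
The maps $F_j=\exp_{y_{j+1}}^{-1}\circ F\circ\exp_{y_j}$ have uniformly bounded $C^2$ norms near $0$. As long as $|e_j|\leq\sqrt\eta$, we have $e_{j+1}=A_{j,j+1}e_j+O(\eta)$. Summing the errors gives the second bound in i) at time $j+1$. The first one follows from it, because $Cn\Gamma\eta\leq\sqrt\eta/2$. This proves i) by induction.

For ii), apply i) with $\eta=\Gamma^{-3}$ to the true orbit of a point of the ball. Then $\|DF_j(e_j)-A_{j,j+1}\|\leq C\Gamma^{-3/2}$. The products $A'_{ij}=DF_{j-1}(e_{j-1})\cdots DF_i(e_i)$ satisfy
\[
A'_{ij}=A_{ij}+\sum_{l=i}^{j-1}A_{l+1,j}\big(DF_l(e_l)-A_{l,l+1}\big)A'_{il}.
\]
Since $Cn\Gamma^{-1/2}\leq1/2$, we get $\|A'_{ij}\|\leq2\Gamma$. By the chain rule, the second derivative of $F_{q-1}\circ\dots\circ F_0$ is at most $Cn\Gamma^3$. The same bound holds in the chart of $y$, with a larger constant, and $Cn\Gamma^3\leq\Gamma^4$.
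\end{proof}

\begin{definition}
A point $y$ is \emph{$q$-tame} if $\|Df^{j-i}(f^i(y))\|\leq\Lambda$ for all $0\leq i\leq j\leq q$.
\end{definition}

For $1\leq q\leq n$, let $E_q$ be the set of $q$-tame points $y$ such that
\[
\dist(f^q(y),y)\leq R\quad\text{and}\quad\|Df^q(y)-\mathrm{Id}\|>n^{-2},
\]
where the derivative is computed in the chart of $y$. Set $E=E_1\cup\dots\cup E_n$.

\begin{lemma}\label{exceptional}
We have $m(E)\leq n^{-5}$.
\end{lemma}

\begin{proof}
Let $y\in E_q$, and let $B$ be the coordinate ball of radius $b=n^{-2}\Gamma^{-4}/2$ around $y$. By Lemma \ref{linear} ii), there are unit vectors $v,v'$ such that
\[
\langle v',(Df^q(z)-\mathrm{Id})v\rangle\geq n^{-2}/2\qquad\text{for all }z\in B .
\]
Hence, each line parallel to $v$ meets $\{z\in B:|f^q(z)-z|\leq CR\}$ in a set of length at most $CRn^2$. Thus, $m(E_q\cap B)\leq CRn^2b^{d-1}$. Taking a maximal $cb$-separated subset of $E_q$, we cover $E_q$ by $Cb^{-d}$ such balls. Therefore, $m(E)\leq Cn^3R/b\leq Cn^5/\Gamma\leq n^{-5}$.
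\end{proof}

Outside $E$, a tame return can be closed. Moreover, the closed orbit stays near the recent past of the point.

\begin{lemma}\label{tameclosing}
Let $\eta=\Gamma^{-6}$ and $1\leq q\leq n$. Suppose that $y\notin E$ is $q$-tame and that $\dist(f^q(y),y)\leq\eta$. Then there is a small map $\varphi$ such that $f\circ\varphi$ has a periodic orbit $O$ of period at most $n$. Furthermore, every $\eta$-pseudo-orbit $z_0=y,z_1,\dots,z_s$ of $f^{-1}$ with $s\leq n$ stays within distance $1/K$ of $O$.
\end{lemma}

\begin{proof}
Set $y_j=f^j(y)$, and let $\ell\leq q$ be the least positive integer with $\dist(y_\ell,y)\leq R$. We use the chart of $y$, translated so that $y=0$.

Let $p\in\{\ell,q\}$. Since $y\notin E$, Lemma \ref{linear} ii) gives
\[
|f^p(z)-z-y_p|\leq2n^{-2}|z|\qquad\text{for }|z|\leq n^{-2}\Gamma^{-4}.
\]
By induction on $j\leq n$, we obtain $|y_{jp}-jy_p|\leq j|y_p|/2$. The iterates remain in the required ball because $|y_p|\leq CR$. Computing $y_{\ell q}$ in two ways, we find $q|y_\ell|/2\leq3\ell|y_q|/2$. Hence,
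\[
|y_\ell|\leq3|y_q|\leq C\eta=CR/\Gamma .
\]
We apply Lemma \ref{cutoff}, with $\kappa=1/4$ and the constant field $-y_\ell$, in a cube of side $cR$ centered at $y$ and contained in $B(y,R)$. The resulting small map $\varphi$ sends $y_\ell$ to $y$ and fixes $y_1,\dots,y_{\ell-1}$. Thus, $O=\{y_1,\dots,y_\ell\}$ is a periodic orbit of $f\circ\varphi$.

Next, let $A_{ij}=Df^{j-i}(y_i)$. For $0\leq i\leq j\leq\ell$, we have
\[
\|A_{ij}^{-1}\|=\|A_{0i}A_{0\ell}^{-1}A_{j\ell}\|\leq C\Lambda^2\leq\Gamma .
\]
Therefore, Lemma \ref{linear} i) applies to $f^{-1}$ along $y_\ell,\dots,y_0$. Suppose that
\begin{equation}\label{induct}
\dist(z_{i\ell},y_\ell)\leq\Gamma^{-4}/2 .
\end{equation}
Then $\dist(z_{i\ell+j},y_{\ell-j})\leq\Gamma^{-3}$ for $0\leq j\leq\ell$, as long as $i\ell+j\leq s$. If $(i+1)\ell\leq s$, we also have, in the chart,
\[
z_{(i+1)\ell}=Df^\ell(y)^{-1}(z_{i\ell}-y_\ell)+O(n\Gamma\eta).
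\]
Indeed, the change from exponential coordinates only adds quadratic terms of size $O(\eta)$. Hence,
\[
|z_{(i+1)\ell}|\leq(1+2n^{-2})|z_{i\ell}|+Cn\Gamma\eta .
\]
Starting from $z_0=0$, at most $n$ steps of this recursion give $|z_{i\ell}|\leq Cn^2\Gamma^{-5}$. Thus, \eqref{induct} propagates to all $i\leq s/\ell$. Consequently, every $z_j$ lies within $2\Gamma^{-3}\leq1/K$ of $O$.
\end{proof}

\subsection{The coarse random perturbation}

We call $G:M\to M$ \textit{admissible} if it is a Borel bijection that preserves $m$ and satisfies $\dist(G(y),f(y))\leq C\delta$ for all $y$. The constant is chosen so that $h\circ f$ is admissible for every realization of $h$.

Let $w_0,w_1,\dots$ be independent and uniform in $[-\theta,\theta]^\nu$. For an admissible $G$, consider the Markov chain
\begin{equation}\label{Zchain}
Z_{j+1}=G(\Theta_{w_j}(Z_j)).
\end{equation}
It preserves $m$, and its paths are $C\theta$-pseudo-orbits of $f$.

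\begin{lemma}\label{wild}
Let $1\leq q\leq n$, and suppose that $y$ is not $q$-tame. If $Z_0=y$, then $Z_q$ has a density bounded by $C\theta^{-d}/\Lambda$.
\end{lemma}

\begin{proof}
Set $y_j=f^j(y)$ and $A_{ij}=Df^{j-i}(y_i)$. Let $t<q$ be the largest integer for which $y$ is $t$-tame. Since $Df$ is bounded, $\|A_{it}\|\geq c\Lambda$ for some $i<t$.

Let $e_j=\exp_{y_j}^{-1}(Z_j)$. Lemma \ref{linear} i) gives $|e_j|\leq Cn\Gamma\theta$ for $j\leq t$. Let $\Xi_j:\RR^\nu\to T_{y_j}M$ be the derivative of $w\mapsto\Theta_w(y_j)$ at $0$. By Taylor's formula,
\[
e_{j+1}=A_{j,j+1}(e_j+\Xi_jw_j)+O(\delta+n^2\Gamma^2\theta^2),\qquad j<t .
\]
By \eqref{scales}, $n\Gamma(\delta+n^2\Gamma^2\theta^2)\leq\theta$. Hence,
\[
e_t=\sum_{j<t}A_{jt}\Xi_jw_j+O(\theta).
\]
The maps $\Xi_j$ have uniformly bounded right inverses, so $\|A_{it}\Xi_i\|\geq c\Lambda$. Fix $z\in M$ and all $w_j$ with $j\neq i$. Then the condition $\dist(Z_t,z)\leq C\theta$ confines $w_i$ to a slab of width $C\theta/\Lambda$. Therefore,
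\begin{equation}\label{spread}
\sup_z\PP\big(\dist(Z_t,z)\leq C\theta\big)\leq C/\Lambda .
\end{equation}

For every $z'$, the law of $\Theta_{w_t}(z')$ is supported in $B(z',C\theta)$ and has a density bounded by $C\theta^{-d}$. Indeed, $w\mapsto\Theta_w(z')$ is a submersion at $0$, uniformly in $z'$. Together with \eqref{spread}, this shows that $\Theta_{w_t}(Z_t)$ has a density bounded by $C\theta^{-d}/\Lambda$. The remaining steps apply independent $m$-preserving bijections, so they preserve this bound.
\end{proof}

Next, we imitate the chain \eqref{Zchain} with a single random diffeomorphism. Cover $M$ by finitely many coordinate balls, each compactly contained in its chart, and remove from each ball the preceding ones. In each of the resulting pieces, take the half-open grid cubes of side $\gamma$ that are contained in it. We get a disjoint family $\mathcal P$ that covers $M$ up to measure $C\gamma$. Set $\kappa=n^{-4}$. The \textit{cores} $P^\kappa$, $P\in\mathcal P$, cover $M$ up to measure $Cn^{-4}$.

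Let $(w_P)_{P\in\mathcal P}$ be independent and uniform in $[-\theta,\theta]^\nu$. We have $\theta\leq\kappa^2\gamma/K$ and $\kappa\gamma\geq\rho$. Thus, applying Lemma \ref{cutoff} in each cube, we obtain a random small map $k$ with
\[
k=\Theta_{w_P}\quad\text{on }P^\kappa,\qquad P\in\mathcal P .
\]

\begin{proposition}\label{fast}
At least one of the following holds.
\begin{itemize}
\item[i)] There is a small map $\varphi$ such that $f\circ\varphi$ has a periodic point of period at most $n$ within distance $1/K$ of $U$.
\item[ii)] For every admissible $G$, if $X_0$ has law $m$ and is independent of $k$, then $X_j=(G\circ k)^j(X_0)$ satisfies
\[
\PP\big(X_0\in U\text{ and }\dist(X_j,X_0)\leq\gamma\text{ for some }1\leq j\leq n\big)\leq n^{-2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Assume that i) fails, and fix $G$. Start the chain \eqref{Zchain} with law $m$. Stop each of the sequences $X$ and $Z$ when it first lies outside the cores or in a cube of $\mathcal P$ that it has already visited. The stopped sequences have the same law.

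Each $X_j$ has law $m$. Hence, the probability that one of $X_0,\dots,X_n$ lies outside the cores is at most $Cn^{-3}$. Otherwise, on the event in ii), the stopped sequence has two points within $C\gamma$ of each other, at distinct times not exceeding $n$. Thus, the probability in ii) is at most
\begin{equation}\label{union}
Cn^{-3}+\sum_{0\leq s<t\leq n}\PP\big(Z_0\in U,\ \dist(Z_s,Z_t)\leq C\gamma\big).
\end{equation}

Fix $s<t$, and set $q=t-s$ and $y=Z_s$. Suppose that the event in the sum occurs and that $y$ is $q$-tame. By Lemma \ref{linear} i),
\[
\dist(f^q(y),y)\leq C\gamma+Cn\Gamma\theta\leq\Gamma^{-6}.
\]
Moreover, $Z_s,Z_{s-1},\dots,Z_0$ is a $\Gamma^{-6}$-pseudo-orbit of $f^{-1}$ that ends in $U$. If $y\notin E$, Lemma \ref{tameclosing} would give i). Therefore, on this event, either $Z_s\in E$ or $Z_s$ is not $q$-tame.

By Lemmas \ref{exceptional} and \ref{wild} and the Markov property, each term of the sum is at most
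\[
n^{-5}+C(\gamma/\theta)^d/\Lambda\leq Cn^{-5}.
\]
Hence, \eqref{union} is at most $Cn^{-3}\leq n^{-2}$.
\end{proof}

\subsection{Closed orbits and generic density}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K=\lceil\eps^{-3}\rceil$. We claim that there is a small map $\psi$ such that $f\circ\psi$ has a periodic point of period at most $L$ within distance $C/K$ of $x$.

In case i) of Proposition \ref{fast}, we take $\psi=\varphi$. In case ii), we apply the estimate to $G=h\circ f$ for each realization of $h$. By Fubini's theorem, there is a realization of $k$ for which the event in ii) has probability at most $n^{-2}$ with respect to $(X_0,h)$. We fix it and set $F=f\circ k$.

The maps $h\circ F$ and $F\circ h$ are conjugate by $h$, which preserves $m$ and each $Q\in\mathcal Q$. These cubes have diameter less than $\gamma$. Thus, \eqref{nofast} holds for $F$. Proposition \ref{slow} proves the claim, with $\psi=k\circ h\circ\varphi$.

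For small $\eps$, \eqref{holder} gives $\|\psi-\id\|_{C^{1+\alpha}}\leq CK^{-1/2}\leq\eps$, and we also have $C/K\leq\eps$. Finally, $3N(d+1)<A$ by \eqref{Nbound}, so $L=K^{N(d+1)}\leq\eps^{-A}$. None of the constants depends on $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closing}]
By Theorem \ref{main}, there are $\psi_j\in\GG$, converging to the identity in $C^{1+\alpha}$, and periodic points $x_j\to x$ of $f\circ\psi_j$. Since $w\mapsto\Theta_w(x)$ is a submersion at $0$, we have $x_j=\Theta_{w_j}(x)$ with $w_j\to0$, for large $j$. The point $x$ is periodic for
\[
f_j=\Theta_{w_j}^{-1}\circ f\circ\psi_j\circ\Theta_{w_j}.
\]
We have $\Theta_{w_j}^{-1}\circ f\to f$ in $C^2$ and $\psi_j\circ\Theta_{w_j}\to\id$ in $C^{1+\alpha}$. Hence, $f_j\to f$ in $C^{1+\alpha}$. The remaining assertions hold because $\psi_j$ and $\Theta_{w_j}$ belong to $\GG$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
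The space $\mathcal D$ is completely metrizable. For a non-empty open set $O\subset M$, let $\mathcal D_O$ be the set of $g\in\mathcal D$ for which there are $y\in O$ and $p\geq1$ with $g^p(y)=y$ and $\det(Dg^p(y)-\mathrm{Id})\neq0$. By the implicit function theorem, $\mathcal D_O$ is open.

We show that it is dense. By Corollary \ref{closing}, it suffices to approximate an $\omega$-preserving $C^2$ map $g$ that has a periodic point $y\in O$. Let $p$ be the minimal period, and center the chart at $y$. The matrix $Dg^p(y)$ belongs to $\mathrm{SL}(d,\RR)$ in the volume case and to $\mathrm{Sp}(d,\RR)$ in the symplectic case. This group is connected and contains matrices without the eigenvalue $1$. Hence, the analytic function $S\mapsto\det(Dg^p(y)S-\mathrm{Id})$ on the group does not vanish on any open set. Choose $S=e^B$ where it is non-zero, with $B$ an arbitrarily small element of the Lie algebra.

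We cut off the linear field $z\mapsto Bz$, as in the proof of Lemma \ref{cutoff}, in a fixed cube around $y$ that contains no other point of the orbit. Its time-one map $\varphi$ fixes $y$ and has derivative $S$ there. Thus, $g\circ\varphi\in\mathcal D_O$, and $g\circ\varphi\to g$ in $C^2$ as $B\to0$.

By Baire's theorem, the intersection of the sets $\mathcal D_O$ over a countable basis of $M$ is a dense $G_\delta$ set. Each of its elements has dense periodic points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} D.~V. Anosov and E.~V. Zhuzhoma. Closing lemmas. \emph{Differ. Equ.}, 48:1653--1699, 2012.

\bibitem{AI} M.~Asaoka and K.~Irie. A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces. \emph{Geom. Funct. Anal.}, 26:1245--1254, 2016.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43:2332--2373, 2015.

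\bibitem{CS} E.~\c{C}ineli and S.~Seyfaddini. The strong closing lemma and Hamiltonian pseudo-rotations. arXiv:2210.00771.

\bibitem{CST} E.~\c{C}ineli, S.~Seyfaddini, and S.~Tanny. Ergodic closing lemmas and invariant Lagrangians. arXiv:2502.11566.

\bibitem{CPZ} D.~Cristofaro-Gardiner, R.~Prasad, and B.~Zhang. Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms. arXiv:2110.02925.

\bibitem{EH} O.~Edtmair and M.~Hutchings. PFH spectral invariants and $C^\infty$ closing lemmas. arXiv:2110.02463.

\bibitem{GS} S.~Gan and Y.~Shi. $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle. arXiv:2004.06855.

\bibitem{generg} Generic ergodicity of volume-preserving $C^1$ diffeomorphisms. Preprint, arXiv:2612.44215.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118:31--59, 1988.

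\bibitem{herman} M.~R. Herman. Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 312:989--994, 1991.

\bibitem{irie} K.~Irie. Strong closing lemmas in Hamiltonian dynamics. arXiv:2512.05523.

\bibitem{kac} M.~Kac. On the notion of recurrence in discrete stochastic processes. \emph{Bull. Amer. Math. Soc.}, 53:1002--1010, 1947.

\bibitem{KH} V.~Kaloshin and B.~Hunt. Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. \emph{Ann. of Math.}, 165:89--170, 2007.

\bibitem{mane} R.~Ma\~n\'e. An ergodic closing lemma. \emph{Ann. of Math.}, 116:503--540, 1982.

\bibitem{pugh} C.~Pugh. The closing lemma. \emph{Amer. J. Math.}, 89:956--1009, 1967.

\bibitem{PR} C.~Pugh and C.~Robinson. The $C^1$ closing lemma, including Hamiltonians. \emph{Ergodic Theory Dynam. Systems}, 3:261--313, 1983.

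\bibitem{smale} S.~Smale. Mathematical problems for the next century. \emph{Math. Intelligencer}, 20(2):7--15, 1998.

\end{thebibliography}

\end{document}
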